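\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{A Parameter-Preserving Search-to-Decision Reduction for Learning with Errors at Every Noise Level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that one-wayness of Learning with Errors (LWE) implies its pseudorandomness with the same dimension, prime modulus $q$, noise width $\sigma$ and number of samples. The reduction runs in time polynomial in $\log q$ for every $\sigma$. Earlier parameter-preserving reductions needed time polynomial in $\sigma$ or in $q/\sigma$, and Bogdanov, Tan and Vasudevan asked whether this dependence can be removed. The same result holds for Learning with Rounding, both for prime moduli and for powers of two. For LWE with an arbitrary composite modulus, we recover the whole secret and lose only a logarithmic factor in the noise. We also give a sample-preserving reduction for Ring-LWE and Module-LWE over power-of-two cyclotomic rings. It applies to every modulus and every number of samples, and loses a fixed polynomial factor in the noise.
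\end{abstract}

\section{Introduction}
We study random noisy linear equations modulo an integer $q$. A secret $s\in\Z_q^n$ and a randomized map $\eta$ on $\Z_q$ define $m$ samples
\begin{equation}\label{samples}
(a_j,b_j),\qquad b_j=\eta(x_j),\qquad x_j=\ip{a_j}{s},
\end{equation}
where the $a_j\in\Z_q^n$ are independent and uniform. In LWE \cite{Regev}, $\eta$ adds a discrete Gaussian error of width $\sigma$. In Learning with Rounding (LWR) \cite{BPR}, it rounds to a smaller modulus. The search problem is to find $s$. The decision problem is to tell \eqref{samples} from \emph{null} samples, in which the $x_j$ are replaced by independent uniform elements of $\Z_q$. Cryptographic constructions usually rely on the decision problem. A search-to-decision reduction turns a distinguisher into a search algorithm. It is \emph{parameter-preserving} if both problems have the same $n,m,q$ and $\eta$.

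The difficult case is that in which $\sigma$ and $q/\sigma$ are both superpolynomial. An error is then too large to guess. Also, a distinguisher may react only to values in a negligible fraction of $\Z_q$, so it need not have any large Fourier coefficient.

Our reduction has two stages. First, we turn the distinguisher into a bounded function $g(a,y)$ that has mean zero in $y$, varies slowly in $y$, and is positive on average at $y=\ip as$. Second, we set one sample aside and denote its vector by $a_0$. We rate guesses $y_j$ for the values $x_j$ by the average
\begin{equation}\label{score}
\frac1{\#Q}\sum_{u\in Q} g\Big(a_0+\sum_j u_ja_j,\ y_0+\sum_j u_jy_j\Big)
\end{equation}
over a randomly shifted box $Q\subset\Z^{m-1}$ that contains the origin. Doubling the $j$th side of $Q$ tests one more binary digit of $x_j$. The digits already found keep the queries in the narrow region where $g$ is informative. A maximal inequality shows that, with noticeable probability, the correct guesses pass all these tests on the same input. The large sieve shows that few wrong guesses pass.

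Several ingredients are known. The function $g$ starts from the standard hybrid argument, which was used for LWR in \cite{BGMRR}. Recovering the errors before the secret follows Micciancio and Mol \cite{MM}. Growing a list one coordinate at a time goes back to \cite{GL,GRS}, and halving intervals with widening windows is as in \cite{AGS}. Averages along randomly shifted progressions, analyzed through their mean square over the shift, are used in sparse Fourier transforms \cite{HIKP} and in numerical integration \cite{CXZ}. Our results compare with earlier work as follows.

\begin{itemize}
\item {\it For prime $q$, our reduction for LWE is parameter-preserving and takes time $\poly(n,m,\log q,1/\epsilon)$ for every $\sigma$, where $\epsilon$ is the advantage of the distinguisher. The reductions in \cite{Regev,Peikert,ACPS,MP} use additional samples, and their cost is polynomial in the largest prime factor of $q$. The parameter-preserving reduction of \cite{MM} has cost polynomial in $\sigma$. The recent one of Bogdanov, Tan and Vasudevan \cite{BTV} has cost polynomial in $q/\sigma$. The first open problem in \cite[Section 1.1]{BTV} asks for cost polylogarithmic in $q$ at all noise levels. Theorem \ref{lwe} solves it.}

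\item {\it For arbitrary $q$, we recover the whole secret with the same $n,m,q$ and lose a factor $O(\log(m\log q/\epsilon))$ in the noise. The earlier route through modulus switching \cite{BLPRS} changes the modulus, uses more samples and loses a factor of order $\sqrt n$. For general composite $q$, the reduction in \cite{BTV} finds only a multiple of the secret. See Theorem \ref{anyq} and Remark \ref{composite}.}

\item {\it For LWR with rounding modulus $p$, our reduction is parameter-preserving and has cost polylogarithmic in $q$ when $q$ is prime, and also when $p$ and $q$ are powers of one prime. For prime $q$, the earlier costs were polynomial in $q$ \cite{BGMRR} or in $p$ \cite{BTV}. See Theorem \ref{lwr}.}

\item {\it For Ring-LWE and Module-LWE of rank $d$ over power-of-two cyclotomic rings, we preserve the ring, rank, modulus and number of samples, with a fixed polynomial loss in the noise. The search-to-decision reductions in \cite{LPR,LS} use additional samples and restrict the modulus. Producing fresh samples by a leftover hash lemma, as in \cite{RSW}, requires multipliers of size about $q^{d/m}$ or more. See Theorem \ref{ring}, which has a separate proof.}
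\end{itemize}

The following notation is used throughout.
\begin{itemize}
\item $[U]=\{0,1,\dots,U-1\}$, $\ex(x)=\exp(2\pi\sqrt{-1}\,x)$, and $\lfloor x\rceil=\lfloor x+1/2\rfloor$.
\item For summable $F:\Z\to\mathbb R$, we write $\widehat F(\xi)=\sum_tF(t)\ex(-t\xi)$.
\item $\TV$ is total variation distance. The \emph{order} of an element of $\Z_q$ or $\Z_q^n$ is its additive order.
\item $\mathcal D_\sigma$ is the distribution on $\Z$ proportional to $\exp(-z^2/2\sigma^2)$.
\item The advantage of a distinguisher $D$ is the absolute difference of its acceptance probabilities on real and on null samples. A call to $D$ counts as one step.
\item Real numbers are handled to polynomially many bits. The resulting exponentially small sampling errors are absorbed in our estimation errors.
\item $C$ denotes an absolute constant, which may change between occurrences.
\end{itemize}

\section{Recovering the Secret from a Distinguisher}
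This section proves a general reduction, Theorem \ref{main}. The secret may have any distribution. The map $\eta$ is efficiently samplable and acts independently on each sample. We fix an integer $2\le W\le q$ and numbers $\kappa\ge1$, $\beta\ge0$, and assume three conditions.

\begin{itemize}
\item[(A)] With each sample the search algorithm knows some $c_j\in\Z_q$ such that $x_j=c_j+e_j$ with $e_j\in[W]$. Given $s$, the triples $(a_j,b_j,c_j)$ are independent.
\item[(B)] For $x=\ip as$ with $a$ uniform, and for every $t\in\Z$,
\[
\E_{a,s}\TV\big(\eta(x+t),\eta(x+t+1)\big)\le\kappa/W .
\]
\item[(C)] There is a real kernel $P^*$ with $\sum_b|P^*(y,b)-\PP\{\eta(y)=b\}|\le\beta$ for all $y$, such that
\[
\sum_{y\in\Z_q}P^*(y,b)\ex(ky/q)=0
\]
for all $b$ and all nonzero $k\in\Z_q$ of order less than $W$.
\end{itemize}
In the parameter-preserving applications, $c_j$ is computed from $b_j$. If $q$ is prime, every nonzero $k$ has order $q\ge W$, so (C) holds with $\beta=0$.

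For $0<\epsilon\le1$, put
\[
L=\lceil\log_2(4mq/\epsilon)\rceil,\qquad \gamma=\frac{\epsilon}{9mL},\qquad K=\frac{4\kappa}{\gamma^2}.
\]
Call $\rho\in\{1,2,4,\dots\}$ \emph{admissible} if $\gamma W/\kappa\le\rho<2^L$. For such $\rho$, let $r$ be the largest power of two not exceeding $\max\{1,\gamma\rho/2\}$. Then $r\ge\gamma\rho/4$, so
\begin{equation}\label{scales}
r\le\rho\le Kr,\qquad W\le Kr.
\end{equation}
Define a filter, which always acts on the last variable, by
\[
\Psi F(t)=\frac1\rho\sum_{z\in[\rho]}\big(F(t+z)-F(t+z+\rho)\big).
\]
It annihilates constants. If $F$ takes values in $[0,1]$, then $|\Psi F|\le1$, and consecutive values of $\Psi F$ differ by at most $2/\rho$. Hence
\begin{equation}\label{lip}
|\Psi F(t)-\Psi F(t')|\le\gamma\qquad\text{whenever }|t-t'|<r .
\end{equation}

For $1\le i\le m$, let $f_i(a,y)$ be the probability that $D$ accepts the following sequence: the first $i-1$ input samples, then $(a,\eta(y))$, then $m-i$ fresh null samples. Thus $f_i$ depends on the input only through its first $i-1$ samples.

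\begin{lemma}\label{pred}
Suppose that $D$ has advantage at least $\epsilon$. After replacing $D$ by $1-D$ if necessary, there are an index $i$ and an admissible $\rho$ such that $g=\Psi f_i$ satisfies
\[
\E\, g(a,\ip as)\ge9\gamma .
\]
The expectation is over $s$, the input, and an independent uniform $a$.
\end{lemma}
\begin{proof}
Let $\phi(t)=\E f_i(a,\ip as+t)$, and let $\bar\phi$ be its mean over $\Z_q$. The differences $\phi(0)-\bar\phi$ telescope over $i$ to the signed advantage. So for a suitable sign and some $i$, we have $\phi(0)-\bar\phi\ge\epsilon/m$.

Let $\phi_\rho$ be the mean of $\phi$ over $[\rho]$. By (B) and by periodicity,
\[
|\phi_\rho-\phi(0)|\le(\rho-1)\kappa/W,\qquad |\phi_\rho-\bar\phi|\le q/\rho .
\]
Let $\rho_0$ be the largest power of two not exceeding $\max\{1,\epsilon W/(4m\kappa)\}$. It is admissible, and the two bounds give $\phi_{\rho_0}-\phi_{2^L}\ge\epsilon/(2m)$. Hence some admissible $\rho$ has $\phi_\rho-\phi_{2\rho}\ge\epsilon/(2mL)$. Finally, $\E g(a,\ip as)=2(\phi_\rho-\phi_{2\rho})$.
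\end{proof}

The next two lemmas are standard. They are a one-sided maximal inequality and a form of the large sieve, for which we repeat Gallagher's argument \cite{Gallagher}.

\begin{lemma}\label{maximal}
Let $h\le1$ be a function on a finite set, and fix a sequence of partitions of this set, each coarser than the previous one. Let $v$ be a uniform point and let $\alpha\ge0$. With probability at least $\E h(v)-\alpha$, the mean of $h$ is at least $\alpha$ on every cell that contains $v$.
\end{lemma}
\begin{proof}
Let $\mathcal B$ be the union of all cells with mean below $\alpha$. It is the disjoint union of the maximal such cells. Thus $\E h(v)\le\alpha+\PP\{v\notin\mathcal B\}$.
\end{proof}

\begin{lemma}\label{sieve}
Let $p(x)=\sum_{w\in[U]}p_w\ex(wx)$. If every half-open arc of $\mathbb R/\Z$ of length $1/U$ contains at most $\mu$ terms of a finite sequence $(z_k)$, then
\[
\sum_k|p(z_k)|^2\le14\mu U\sum_w|p_w|^2 .
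\]
\end{lemma}
\begin{proof}
On such an arc $J$, we have $\sup_J|p|^2\le U\int_J|p|^2+2\int_J|pp'|$. Sum over $U$ arcs that partition the circle, and use $\|p'\|_2\le2\pi U\|p\|_2$.
\end{proof}

We now bound the number of guesses with a high score. The first bound concerns a single coordinate that is only partly determined.

\begin{lemma}\label{lines}
Let $U$ divide $r$, put $d=r/U$, and let $F:[U]\times\Z\to[0,1]$. Fix $e\in[W]$ and put $\Delta=(d\Z\cap[W])-e$. For uniform $v\in[U]$, the expected number of $\delta\in\Delta$ with
\begin{equation}\label{highline}
\frac1U\sum_{w\in[U]}\Psi F\big(w,(w-v)\delta\big)\ge3\gamma
\end{equation}
is at most $CLK^4/\gamma^2$.
\end{lemma}
\begin{proof}
At most two elements of $\Delta$ satisfy $|\delta|<d$. Split the others into at most $L$ classes $M\le|\delta|<2M$, where $d\le M<W$. Fix a class, and put
\[
R_\delta(c)=\frac1U\sum_{w\in[U]}\Psi F(w,c+w\delta).
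\]
The left side of \eqref{highline} is $R_\delta(-v\delta)$. For $t\in[r]$, the value $R_\delta(-v\delta+t)$ involves $F$ only where its last argument has absolute value at most $T=2MU+3\rho$. We may therefore set $F$ to zero outside this range. Since $\rho\le Kr=KUd$, we have $T\le5KMU$.

Fix $0<|\xi|\le1/2$ and write $x=\rho|\xi|$. The Fourier multiplier $\psi$ of $\Psi$ satisfies
\[
|\psi(\xi)|=\frac{2\sin^2(\pi\rho\xi)}{\rho|\sin\pi\xi|}\le\min\{\pi^2x,1/x\},
\]
and
\[
\widehat{R_\delta}(\xi)=\frac{\psi(\xi)}U\sum_w\widehat F(w,\xi)\ex(w\delta\xi).
\]
The real numbers $\delta\xi$ are $d|\xi|$-separated and lie in an interval of length $W|\xi|$. By \eqref{scales}, the number of them that fall modulo one in an arc of length $1/U$ is at most
\[
\mu=(2+W|\xi|)\Big(1+\frac1{r|\xi|}\Big)\le2K^2(1+x)(1+1/x).
\]
Thus $|\psi(\xi)|^2\mu\le CK^2$. Apply Lemma \ref{sieve}, integrate in $\xi$, and use Parseval's identity. This gives
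\begin{equation}\label{energy}
\sum_\delta\sum_{c\in\Z}R_\delta(c)^2\le\frac{CK^2}U\sum_{w,t}F(w,t)^2\le CK^3MU,
\end{equation}
where $\delta$ runs over the class.

Suppose that a pair $(\delta,v)$ satisfies \eqref{highline}. By \eqref{lip}, $R_\delta(-v\delta+t)\ge2\gamma$ for all $t\in[\min\{r,M\}]$. For fixed $\delta$, these arguments are distinct for distinct $(v,t)$, because $|\delta|\ge M$. By \eqref{energy}, the number of such pairs is at most
\[
\frac{CK^3MU}{\gamma^2\min\{r,M\}}\le\frac{CK^4U}{\gamma^2}.
\]
Divide by $U$ and sum over the classes.
\end{proof}

The second bound concerns all completed coordinates together. It does not grow with their number, and it is the only place where (C) is needed.

\begin{lemma}\label{planes}
Let $F:\Z_q^j\times\Z_q\to[0,1]$. Suppose that $|F-F^*|\le\gamma/2$ for a real function $F^*$ whose Fourier transform in the last variable vanishes at every nonzero $k$ of order less than $W$. Fix $e\in[W]^j$. For uniform $v\in\Z_q^j$, the expected number of $\delta\in[W]^j-e$ with
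\begin{equation}\label{highplane}
\E_{w\in\Z_q^j}\,\Psi F\big(w,\ip{w-v}{\delta}\big)\ge3\gamma
\end{equation}
is at most $1+4K/\gamma^2$.
\end{lemma}
\begin{proof}
Put $\Gamma=\Psi F^*$. Then $|\Gamma-\Psi F|\le\gamma$ and $|\Gamma|\le2$. Let $\widetilde\Gamma(l,k)$ be the Fourier coefficients of $\Gamma$ on $\Z_q^j\times\Z_q$, normalized as averages. Then
\[
R_\delta(t):=\E_w\Gamma(w,t+\ip w\delta)=\sum_{k\in\Z_q}\widetilde\Gamma(-k\delta,k)\ex(kt/q).
\]
Only $k$ of order at least $W$ contribute, since $\Psi$ removes $k=0$. For such $k$, the map $\delta\mapsto k\delta\in\Z_q^j$ is injective on $[W]^j-e$. Parseval's identity therefore gives
\begin{equation}\label{pars}
\sum_\delta\E_{t\in\Z_q}R_\delta(t)^2\le4 .
\end{equation}

Let $\delta\ne0$, let $p_\delta$ be the probability of \eqref{highplane}, and put $h=\gcd(\delta_1,\dots,\delta_j,q)<W$. The value $c=-\ip v\delta$ is uniform on the $q/h$ multiples of $h$, and \eqref{highplane} depends on $v$ only through $c$. When it holds, \eqref{lip} gives $R_\delta(c+t)\ge\gamma$ for all $t\in[\min\{r,h\}]$. Hence
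\[
\E_tR_\delta(t)^2\ge p_\delta\gamma^2\min\{r,h\}/h\ge p_\delta\gamma^2/K .
\]
Now \eqref{pars} gives $\sum_{\delta\ne0}p_\delta\le4K/\gamma^2$.
\end{proof}

\begin{theorem}\label{main}
Assume {\rm(A)}, {\rm(B)}, and {\rm(C)} with $\beta\le\gamma/2$. Assume also that
\begin{equation}\label{rank}
m\ge n+2,\qquad\text{or}\qquad q\text{ is prime and }s\text{ is uniform}.
\end{equation}
Given a distinguisher for $m$ samples with advantage at least $\epsilon$, one can compute from $m$ samples a list that contains $s$ with probability at least $\epsilon/(18mL)$. The running time is $\poly(n,m,\log q,\kappa,1/\epsilon)$. In particular, a random element of the list equals $s$ with inverse polynomial probability.
\end{theorem}
\begin{proof}
We try both signs of $D$, every $i$ and every admissible $\rho$, and output the union of the resulting lists. It suffices to analyze the choice given by Lemma \ref{pred}. Give the $i$th sample the index $0$, and number the others $1,\dots,N$, where $N=m-1$. The vector $a_0$ is uniform and independent of $s$ and the other $N$ triples, and hence of $g$.

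We also try each of the at most $K+1$ multiples $\theta_0$ of $r$ in $[W]$. We consider the one with $0\le e_0-\theta_0<r$.

\medskip\noindent\emph{Boxes and scores.}
Choose $v\in[qr]^N$ uniformly. A \emph{level} is a pair $(j,U)$, where $1\le j\le N$ and either $U$ is a power of two with $2\le U\le r$, or $U=qr$. At level $(j,U)$, partition $[qr]^N$ into the cells
\[
[qr]^{j-1}\times(kU+[U])\times\{w_{j+1}\}\times\dots\times\{w_N\}.
\]
In the lexicographic order of the levels, each partition is coarser than the previous one. Let $Q_{j,U}$ be the cell containing $v$, translated by $-v$. Put $G(a,t)=g(a,\ip as+t)$. For $\delta\in\Z^j$, define
\[
S_{j,U}(\delta)=\E_{u\in Q_{j,U}}\,G\Big(a_0+\sum_{l\le j}u_la_l,\ \sum_{l\le j}u_l\delta_l\Big).
\]

Let $\theta\in[W]^j$ be a guess for $e_{\le j}=(e_1,\dots,e_j)$. Take $Q=Q_{j,U}$ and $y_l=c_l+\theta_l$ for $0\le l\le j$ in \eqref{score}. By \eqref{lip}, that average is within $\gamma$ of $S_{j,U}(\theta-e_{\le j})$. Two calls to $D$ give an unbiased estimate of it with values in $[-1,1]$. By Hoeffding's inequality, we can therefore estimate $S_{j,U}(\theta-e_{\le j})$ within $2\gamma$. We use enough repetitions that all estimates below are this accurate, except with total probability $\gamma/4$. A guess \emph{passes} if its estimate is at least $5\gamma$. So a guess passes if $S_{j,U}\ge7\gamma$, and it passes only if $S_{j,U}\ge3\gamma$.

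\medskip\noindent\emph{The algorithm.}
Let $Z=CmL^2K^4/\gamma^3$ with $C$ large. The list $\mathcal L_0$ consists of the empty prefix. For $j=1,\dots,N$, do the following.
\begin{enumerate}
\item For each prefix in $\mathcal L_{j-1}$, start with the multiples of $r$ in $[W]$ as candidates for $\theta_j$. For $U=2,4,\dots,r$, replace each candidate $\theta_j$ by $\theta_j$ and $\theta_j+r/U$. Keep those that lie in $[W]$ and, appended to the prefix, pass at level $(j,U)$. Discard the prefix if more than $Z$ are ever kept.
\item Test all the resulting vectors in $[W]^j$ at level $(j,qr)$. Those that pass form $\mathcal L_j$. Stop with an empty list if $\#\mathcal L_j>Z$.
\end{enumerate}
For each $\theta\in\mathcal L_N$, use the Smith normal form to solve the system $\ip{a_j}{s'}=c_j+\theta_j$, $1\le j\le N$, modulo $q$. Output all its solutions if there are at most $Z$. The bound $Z$ makes the running time polynomial.

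\medskip\noindent\emph{The correct guesses pass.}
Put $a^*=a_0-\sum_lv_la_l$. Condition on $s$, on the triples $1,\dots,N$, and on $a^*$. Since $a_0$ was uniform and independent, $v$ is still uniform. Write
\[
a(w)=a^*+\sum_lw_la_l,\qquad h(w)=G(a(w),0).
\]
Then $h(v)=g(a_0,\ip{a_0}s)$, and $S_{j,U}(0)$ is the mean of $h$ over the cell containing $v$. Apply Lemma \ref{maximal} with $\alpha=8\gamma$, remove the conditioning, and use Lemma \ref{pred}. We obtain
\begin{equation}\label{all}
\PP\{S_{j,U}(0)\ge8\gamma\text{ at every level}\}\ge\gamma .
\end{equation}
Suppose that this event occurs. Then $e_{\le j}$ passes at level $(j,qr)$. At a level with $U\le r$, put $d=r/U$, and consider the correct prefix followed by $\theta_j=d\lfloor e_j/d\rfloor$. For $u\in Q_{j,U}$,
\[
|u_j(\theta_j-e_j)|\le(U-1)(d-1)<r .
\]
By \eqref{lip}, this guess has score at least $7\gamma$, so it passes. It is generated from the corresponding candidate with spacing $2d$, and it equals $e_j$ when $d=1$. Thus $s$ is output unless the bound $Z$ is exceeded.

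\medskip\noindent\emph{The lists stay short.}
Keep the same conditioning, and put $F_0(w,t)=f_i(a(w),\ip{a(w)}s+t)$.

At a level with $U\le r$, condition also on the cell containing $v$. The position of $v_j$ in its interval of length $U$ is then uniform. Let $F$ be the restriction of $F_0$ to this cell, averaged over the first $j-1$ coordinates. For the correct prefix, the scores are exactly the averages in \eqref{highline}. By Lemma \ref{lines}, the expected number of its extensions with score at least $3\gamma$ is at most $CLK^4/\gamma^2$.

At level $(j,qr)$, condition instead on $v_{j+1},\dots,v_N$. Regard $F_0$ as a function of $w_1,\dots,w_j$ and $t$ modulo $q$. In the definition of $f_i$, replace the law of $\eta(y)$ by $P^*(y,\cdot)$. By (C), this gives a function $F^*$ as required in Lemma \ref{planes}. So the expected number of vectors in all of $[W]^j$ with score at least $3\gamma$ is at most $1+4K/\gamma^2$.

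It remains to count the solutions of the correct linear system. A vector of order $M$ is orthogonal to $a_1,\dots,a_N$ with probability $M^{-N}$. Hence the expected number of solutions is at most $\sum_{M\mid q}M^{n+1-m}$. If $m\ge n+2$, this is at most $1+\ln q$. Suppose instead that $q$ is prime and $s$ is uniform. Real and null samples then have the same conditional law whenever all $m$ vectors are linearly independent. So $\epsilon\le q^{m-n}/(q-1)$, and the sum is at most $1+2/\epsilon$.

There are at most $mL$ levels, so the sum of all these counts has expectation at most $\gamma Z/4$. By Markov's inequality, it exceeds $Z$ with probability at most $\gamma/4$. Subtracting this and the estimation failure probability from \eqref{all} leaves $\gamma/2=\epsilon/(18mL)$.
\end{proof}

\section{Reduction for Learning with Errors}
In LWE of width $\sigma$, the map $\eta$ adds a sample of $\mathcal D_\sigma$ modulo $q$. Throughout this section we assume \eqref{rank} and put $\ell=\ln(100mL/\epsilon)$. We first record a lemma that provides (C) for composite moduli.

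\begin{lemma}\label{band}
If $\sigma\ge M\ge2$, there is a real sequence $\mathcal D^*$ with $\|\mathcal D^*-\mathcal D_\sigma\|_1\le C\exp(-\sigma^2/M^2)$ whose Fourier transform vanishes for $1/M\le|\xi|\le1/2$.
\end{lemma}
\begin{proof}
By Poisson summation, for $|\xi|\le1/2$,
\[
|\widehat{\mathcal D_\sigma}(\xi)|+\sigma^{-1}|\widehat{\mathcal D_\sigma}{}'(\xi)|\le C\exp(-\pi^2\sigma^2\xi^2).
\]
Let $\omega$ be the even function that equals $1$ for $|\xi|\le1/(2M)$, vanishes for $|\xi|\ge1/M$, and is linear in between. Define $\widehat{\mathcal D^*}=\omega\widehat{\mathcal D_\sigma}$ and $h=(1-\omega)\widehat{\mathcal D_\sigma}$. The function $h$ obeys the displayed bound as well, and it vanishes for $|\xi|\le1/(2M)$. The Cauchy--Schwarz inequality with weight $1+z^2/\sigma^2$ gives
\[
\|\mathcal D^*-\mathcal D_\sigma\|_1\le C\sqrt\sigma\,\big(\|h\|_2+\sigma^{-1}\|h'\|_2\big)\le C\exp(-\sigma^2/M^2).\qedhere
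\]
\end{proof}

\begin{theorem}\label{lwe}
Let $\sigma>0$ and let $q$ be prime. A distinguisher with advantage $\epsilon$ for LWE with parameters $(n,m,q,\sigma)$ yields a search algorithm for LWE with the same parameters. It runs in time $\poly(n,m,\log q,1/\epsilon)$ and outputs a list that contains $s$ with probability $\Omega(\epsilon/(mL))$.

The same holds for composite $q$ if no divisor $M$ of $q$ with $1<M<q$ lies in the interval $[\sigma/(C\sqrt\ell),\,C(1+\sigma)\sqrt\ell\,]$.
\end{theorem}
\begin{remark}
For example, let $q$ be a prime near $2^{\sqrt n}$ and let $\sigma=\sqrt q$. The reductions of \cite{MM} and \cite{BTV} then both have cost $2^{\Omega(\sqrt n)}$, whereas ours is polynomial. For prime $q$, Theorem \ref{main} also covers uniform noise on an interval of any length, with $\kappa=1$. It covers every noise distribution on an interval of polynomial length $W$, with $\kappa=W$.
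\end{remark}
\begin{proof}[Proof of Theorem \ref{lwe}]
We use two standard consequences of Poisson summation. The largest atom of $\mathcal D_\sigma$ is at most $1/(\sqrt{2\pi}\sigma)$, and its mass outside $[-t,t]$ is at most $2\exp(-t^2/2\sigma^2)$.

Let $\chi$ be $\mathcal D_\sigma$ conditioned on $[-B,B]$, where $B=\lceil3\sigma\sqrt\ell\rceil$. The removed mass is at most $\exp(-2\ell)$. So $D$ has advantage at least $\epsilon/2$ for noise $\chi$. Moreover, with probability at least $1/2$ all input errors lie in $[-B,B]$, and given this event they have law $\chi^m$. It suffices to apply Theorem \ref{main} to $\chi$ with advantage $\epsilon/2$. For this, $\beta\le\exp(-\ell)$ is enough.

Condition (A) holds with $W=\min\{q,2B+1\}$ and $c_j=b_j-B$. Since $\chi$ is unimodal, its distance from its unit translate equals its largest atom, which is at most $\min\{1,1/\sigma\}$. Thus (B) holds with $\kappa=O(\sqrt\ell)$.

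Let $M$ be the largest divisor of $q$ below $W$. If $M=1$, which includes the case of prime $q$, then (C) holds with $\beta=0$. Otherwise $M<\sigma/(C\sqrt\ell)$ by hypothesis. Every nonzero $k$ of order less than $W$ has order at most $M$, so $k/q$ is at distance at least $1/M$ from $\Z$. Let $P^*(y,b)$ be the sum of $\mathcal D^*(z)$ over $z\equiv b-y\pmod q$. By Lemma \ref{band}, (C) holds with $\beta\le2\exp(-2\ell)+C\exp(-\sigma^2/M^2)$. This is at most $\exp(-\ell)$ if the constant in the hypothesis is large enough.
\end{proof}

\begin{theorem}\label{anyq}
Let $q\ge2$ be arbitrary, $\sigma_0\ge\sqrt\ell$, and $\sigma\ge C\ell\sigma_0$. A distinguisher with advantage $\epsilon$ for LWE with parameters $(n,m,q,\sigma)$ yields a search algorithm for LWE with parameters $(n,m,q,\sigma_0)$. The running time and success probability are as in Theorem \ref{lwe}. The factorization of $q$ is not needed.
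\end{theorem}
\begin{remark}\label{composite}
The second open problem in \cite{BTV} asks for exact recovery of the secret for arbitrary composite $q$. The obstacle noted there is that a distinguisher may read its input only modulo a divisor $M$ of $q$. This does us no harm when $M\ge W$, because we look for each $x_j$ in an interval of length $W$. Our answer is nevertheless partial. If $q$ has a divisor close to $\sigma$, the noise is preserved only up to the factor $O(\ell)$.
\end{remark}
\begin{proof}[Proof of Theorem \ref{anyq}]
Truncate $\mathcal D_{\sigma_0}$ to $\chi$ as before, and compute $c_j$ from the original samples. Then $W=O(\sigma_0\sqrt\ell)$. Next add fresh noise $\mathcal D_{\sigma_1}$ to each sample, where $\sigma_1^2=\sigma^2-\sigma_0^2$. The triples satisfy (A) for the noise $\chi*\mathcal D_{\sigma_1}$.

Completing the square shows that $(\mathcal D_{\sigma_0}*\mathcal D_{\sigma_1})(y)$ is proportional to
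\[
\exp\Big(-\frac{y^2}{2\sigma^2}\Big)\sum_{z\in\Z}\exp\Big(-\frac{(z-y\sigma_0^2/\sigma^2)^2}{2\sigma_2^2}\Big),\qquad\sigma_2=\frac{\sigma_0\sigma_1}{\sigma}\ge\frac{\sigma_0}{\sqrt2}.
\]
By Poisson summation, the last sum is constant in $y$ up to a relative error of $3\exp(-\pi^2\sigma_0^2)$. So $D$ has advantage at least $\epsilon/2$ for $\chi*\mathcal D_{\sigma_1}$. The width $\sigma_1$ is at least a large constant times $W\sqrt\ell$. Hence (B) holds with $\kappa=1$. Lemma \ref{band}, applied with width $\sigma_1$ and $M=W$, shows that $\chi*\mathcal D^*$ gives (C) with $\beta\le\exp(-\ell)$. Apply Theorem \ref{main}.
\end{proof}

\section{Reduction for Learning with Rounding}
For $2\le p<q$, LWR uses the map $\eta(y)=\lfloor py/q\rceil\bmod p$.

\begin{theorem}\label{lwr}
Let $n\ge3$ and let $s$ be uniform. Suppose that $q$ is prime, or that $p$ and $q$ are powers of the same prime and $m\ge n+2$. A distinguisher with advantage $\epsilon$ for LWR with parameters $(n,m,q,p)$ yields a search algorithm for the same parameters. The running time and success probability are as in Theorem \ref{lwe}.
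\end{theorem}
\begin{proof}
The fibers of $\eta$ are cyclic intervals of at most $W=\lceil q/p\rceil$ points, which gives (A).

For $h\mid q$, we have $\gcd(s_1,\dots,s_n,q)=h$ with probability at most $h^{-n}$, and then $\ip as$ is uniform on $q/h$ values. So each value of $\ip as$ has probability at most $q^{-1}\sum_{h\mid q}h^{1-n}\le2/q$. There are $p$ values of $y$ with $\eta(y)\ne\eta(y+1)$. Since $W\le2q/p$, (B) holds with $\kappa=4$.

For prime $q$, (C) is automatic. In the other case, every fiber has exactly $W=q/p$ points, and every order less than $W$ divides $W$. A nontrivial character of such an order sums to zero on each fiber. Thus (C) holds with $\beta=0$, and Theorem \ref{main} applies.
\end{proof}

\section{Reduction over Cyclotomic Rings}
The notation of this section is independent of Section 2. Let $n$ be a power of two, $R=\Z[X]/(X^n+1)$, $R_q=R/qR$, and $R_{\mathbb R}=R\otimes\mathbb R$. Norms, inner products and rounding refer to coefficient vectors. Decision Module-LWE asks to distinguish $(A,As+\lfloor Y\rceil)$ from a uniform pair. Here $A\in R_q^{m\times d}$ and $s\in R_q^d$ are uniform, and $Y\in R_{\mathbb R}^m$ has independent $N(0,\sigma^2)$ coefficients. Ring-LWE is the case $d=1$.

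\begin{theorem}\label{ring}
Fix $\nu,C_0>0$. Let $n$ be sufficiently large, let $d,m,\log q,1/\epsilon\le n^{C_0}$, and let $n^{1/2+\nu}\le\sigma\le q$. Put $B=\sigma n^{-1/2-\nu}$. A distinguisher $D$ with advantage $\epsilon$ yields a polynomial-time algorithm with the following property for at least an $\epsilon/4$ fraction of the matrices $A$. For every $s$ and every $e\in R^m$ with $\|e\|\le B$, it recovers $e$ from $(A,As+e)$ with probability at least $2/3$.
\end{theorem}
\begin{remark}
Rounded Gaussian errors of width $\sigma_0\ge1$ have norm at most $3\sigma_0\sqrt{nm}$ with high probability. So the loss in width is $O(n^{1+\nu}\sqrt m)$. It does not depend on $q$ or $\epsilon$, even for $d=1$ and $m=2$. Once $e$ is known, linear algebra gives $s$ up to the kernel of $A$. Varying the noise in one complex embedding at a time is an idea from \cite{PRS}.
\end{remark}
\begin{proof}[Proof of Theorem \ref{ring}]
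For a root $\zeta$ of $X^n+1$, let $V_\zeta\subset R_{\mathbb R}$ be the plane of elements that vanish at all roots other than $\zeta^{\pm1}$. Put $x^\zeta=\sqrt{2/n}\,x(\zeta)$. Then $|x^\zeta|$ is the length of the projection of $x$ onto $V_\zeta$, and $\|x\|^2=\frac12\sum_\zeta|x^\zeta|^2$.

For $\rho\ge\sigma$, let $Y_{\zeta,\rho}$ be a centered Gaussian with standard deviation $\rho$ on $V_\zeta^m$ and $\sigma$ on its orthogonal complement. Let $\|\cdot\|_{\zeta,\rho}$ be the Euclidean norm in which $Y_{\zeta,\rho}$ is standard. Define
\[
F_{A,\zeta,\rho}(z)=\PP\{D(A,As'+\lfloor z+Y_{\zeta,\rho}\rceil)=1\},
\]
where $s'$ is uniform. Differentiating the Gaussian density gives, for $F=F_{A,\zeta,\rho}$,
\begin{equation}\label{deriv}
\Big|\frac{d^j}{dt^j}F(z+tx)\Big|\le\sqrt{j!}\,\|x\|_{\zeta,\rho}^j .
\end{equation}

\medskip\noindent\emph{Measuring a derivative.}
Suppose that we hold $b=As+x$ with $x\in R^m$ and $\|x\|_{\zeta,\rho}\le n^{-\nu/2}$. For an integer $t$, the distinguisher accepts $(A,\,tb+As'+\lfloor z+Y_{\zeta,\rho}\rceil)$ with probability $F(z+tx)$. Interpolate these values at $t=0,\dots,j$ and differentiate at $0$. By \eqref{deriv}, the result differs from $\ip{\nabla F(z)}x$ by $O_j(n^{-\nu(j+1)/2})$. With $j$ a large constant, we can thus estimate $\ip{\nabla F(z)}x$ to any prescribed inverse polynomial accuracy. The same is true for a known real vector $x$ with this norm bound.

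\medskip\noindent\emph{Every embedding matters.}
Each component of $Y_{\zeta,\rho}$, reduced modulo $qR$, has Fourier coefficients
\[
\exp\big(-2\pi^2(\sigma^2\|y\|^2+(\rho^2-\sigma^2)|y^\zeta|^2)/q^2\big),\qquad y\in R .
\]
Those with $\|y\|>nq^2$ sum to at most $\exp(-\pi^2n^2q^2)(1+q)^n\le2^{-n}$. There are at most $(3nq^2)^n$ other nonzero $y$. Each has $|y(\zeta)|\ge(nq)^{-2n}$, because the product of its values at all roots is a nonzero integer. Hence, for some $J=O(n\log(nq))$ and $\rho=2^J\sigma$, the noise modulo $q$ is within distance $\epsilon/4$ of uniform.

For at least an $\epsilon/2$ fraction of the matrices $A$, the advantage conditioned on $A$ is at least $\epsilon/2$. Fix such an $A$ and a root $\zeta$. By telescoping, some $\rho\in\{2^t\sigma:t\in[J]\}$ satisfies
\[
\frac\epsilon{4J}\le|F_{A,\zeta,2\rho}(0)-F_{A,\zeta,\rho}(0)|=|\E\ip{\nabla F_{A,\zeta,\rho}(z)}{Y'}|.
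\]
Here $Y'$ is a centered Gaussian of variance $3\rho^2$ on $V_\zeta^m$, and $z=tY'$ with $t$ uniform in $[0,1]$. Write $(g_1,\dots,g_m)$ for the gradient. Since $\E\|Y'\|^2=6m\rho^2$, some index $l$ satisfies
\begin{equation}\label{sens}
\E_z|g_l^\zeta|^2\ge\alpha^2/\rho^2,\qquad\alpha=\epsilon/(10mJ).
\end{equation}
Let $\mathcal S_{\zeta,\rho,l}$ be the set of all matrices that satisfy \eqref{sens}.

\medskip\noindent\emph{Multipliers.}
Put $H=n^{1/2+\nu/4}$. For real $y$, take the element of $V_\zeta$ with value $y$ at $\zeta$, and round its coefficients independently and without bias. By Hoeffding's inequality, the result $v_y\in R$ satisfies
\[
|v_y(\zeta)-y|\le H,\qquad|v_y(\zeta')|\le H\quad(\zeta'\ne\zeta^{\pm1})
\]
with probability $1-o(1)$. We repeat the rounding until this holds.

Choose an integer $a$ with $\zeta^a=\ex(1/(2n))$, and put $c_1=(1-X^a)^k$, where the constant $k$ is fixed below. All values of $c_1$ at roots have modulus at most $2^k$, and $\tau:=|c_1(\zeta)|\le(\pi/n)^k$. Put
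\[
U=\frac{H\rho}{\tau\sigma},\qquad u=v_y-v_{y'},\qquad c_2=v_{2H\rho/\sigma},
\]
where $y,y'$ are uniform in $[0,U]$ and all choices are independent. For $l'\ne l$, let $T_u$ be the operation that adds $u$ times row $l'$ to row $l$.

Let $N_0=nJm^2$ be the number of tuples $(\zeta,\rho,l,l')$, and put $p_0=\epsilon/(4N_0)$. For a tuple with $l\ne l'$, let $\mathcal B$ consist of those $A\in\mathcal S_{\zeta,\rho,l}$ for which $\PP_u\{T_uA\in\mathcal S_{\zeta,\rho,l}\}<p_0$. We have $T_u=T_{v_y}T_{v_{y'}}^{-1}$, and these operations preserve the uniform distribution. Therefore
\[
\PP(\mathcal B)^2\le\E_A\big(\PP\{T_{v_y}A\in\mathcal B\mid A\}\big)^2=\PP\{A\in\mathcal B,\ T_uA\in\mathcal B\}\le p_0\PP(\mathcal B).
\]
So $\PP(\mathcal B)\le p_0$. Call $A$ \emph{good} if its conditional advantage is at least $\epsilon/2$ and it lies in none of the sets $\mathcal B$. At least an $\epsilon/4$ fraction of the matrices are good.

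\medskip\noindent\emph{The measurements determine $e$.}
Fix a good $A$. Choose a tuple $(\zeta,\rho,l,l')$ and $h\in[n]$ uniformly, and draw $z,u,c_2$ as above. Let $(T,c)=(T_u,c_1)$ if $l\ne l'$, and $(T,c)=(I,c_2)$ otherwise. Define the random linear functional
\[
\Lambda(e)=\ip{g}{X^hcTe},\qquad g=\nabla F_{TA,\zeta,\rho}(z).
\]
The operator $cT$ has norm $O_k(H\rho/\sigma)$ on $V_\zeta^m$ and $O_k(H)$ on its complement. Hence, for $\|e\|\le B$,
\[
\|X^hcTe\|_{\zeta,\rho}=O_k(HB/\sigma)\le n^{-\nu/2}.
\]
So we can estimate $\Lambda(e)$ from the pair $(TA,\,X^hcT(As+e))$.

Put $\mathcal Q(e)=(\E\Lambda(e)^2)^{1/2}$ for real $e$. Orthogonality of the $n$th roots of unity gives
\[
\sum_i\overline{g_i^\zeta}\,x_i^\zeta=\frac2n\sum_{h\in[n]}\zeta^{-h}\ip g{X^hx}.
\]
So for every fixed tuple, with the $L^2$ norm taken over the remaining randomness,
\begin{equation}\label{frame}
\Big\|c(\zeta)\sum_i\overline{g_i^\zeta}\,(Te)_i^\zeta\Big\|_{L^2}\le2\sqrt{N_0}\,\mathcal Q(e).
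\end{equation}
By \eqref{deriv}, we always have $\sum_i|g_i^\zeta|^2\le\rho^{-2}$.

Fix $\zeta$, and choose $\rho,l$ with $A\in\mathcal S_{\zeta,\rho,l}$. First let $l'\ne l$. The probability that $|u(\zeta)|\le p_0U/8$ is at most $p_0/4+4H/U$. This is at most $p_0/2$ if $\tau\le p_0/16$. Thus, with probability at least $p_0/2$, both $T_uA\in\mathcal S_{\zeta,\rho,l}$ and $|u(\zeta)|>p_0U/8$. It follows that
\[
\|g_l^\zeta u(\zeta)\|_{L^2}\ge\alpha p_0^{3/2}U/(12\rho).
\]
The sum in \eqref{frame} equals $\overline{g_l^\zeta}u(\zeta)e_{l'}^\zeta$ plus a term of modulus at most $\|e\|/\rho$. Since $\tau U/\rho=H/\sigma$, we get
\[
|e_{l'}^\zeta|\le\frac{12}{\alpha p_0^{3/2}}\Big(2\sqrt{N_0}\,\frac\sigma H\,\mathcal Q(e)+\tau\|e\|\Big).
\]
Now take $l'=l$. From $|c_2(\zeta)|\ge H\rho/\sigma$, \eqref{sens} and \eqref{frame}, we get
\[
\alpha|e_l^\zeta|\le2\sqrt{N_0}\,\frac\sigma H\,\mathcal Q(e)+\Big(\sum_{i\ne l}|e_i^\zeta|^2\Big)^{1/2}.
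\]
Combining these bounds over all $\zeta$ gives $\|e\|\le P\cdot(B\mathcal Q(e)+\tau\|e\|)$, where $P=n^{O(1)}$ does not depend on $k$. Choose the constant $k$ so that $\tau\le\min\{p_0/16,1/(2P)\}$. Viewing $\Lambda$ as a vector, we conclude that
\[
(2PB)^{-2}I\preceq\Sigma:=\E[\Lambda\Lambda^{\top}]\preceq B^{-2}I .
\]

\medskip\noindent\emph{Decoding.}
We can estimate each sampled $\Lambda$ by evaluating it at $B$ times the coordinate vectors. Both $B\|\Lambda\|$ and $|\Lambda(e)|$ are at most $1$. So polynomially many samples estimate $B^2\Sigma$ and $B\Sigma e=\E[\Lambda(e)B\Lambda]$ to any inverse polynomial accuracy. Solving the linear system gives $\tilde e$ with $\|\tilde e-e\|\le B/4$, with high probability. Since $e$ is integral, $\|\lfloor\tilde e\rceil-e\|\le B/2$.

Replace $b=As+e$ by $2(b-\lfloor\tilde e\rceil)$. The matrix is unchanged, and the new error again has norm at most $B$, so we may repeat. After $t$ rounds we know $2^te$ within distance $B$. This determines $e$ as soon as $2^t>2B$. A union bound over the $O(\log q)$ rounds completes the proof.
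\end{proof}

\section{Future Work}
Three questions remain. The first is whether the logarithmic loss in Theorem \ref{anyq} can be removed, in particular for Gaussian noise and a power-of-two modulus. The second is whether the noise can be preserved over rings. There, a nonzero multiplier cannot be small in all embeddings, and our proof pays for this with a polynomial factor. The third concerns tightness. We have not optimized the polynomials in our running times, and much smaller exponents would be needed for the reductions to bear on concrete parameters.

\end{document}
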